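# The Einstein Equation as an Equation for Renormalized Area

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find a scalar equation relating the renormalized area of a minimal disc to its second variation in the boundary curve. It holds for every Einstein metric with a smooth conformal compactification, Riemannian or Lorentzian. For an arbitrary metric, its defect is the integral over the disc of the tangential trace of $\mathrm{Ric}+ng$. In dimension at least four, the equation holds near a curve exactly when the metric is a Ricci soliton near the disc. In Riemannian signature, the equation together with conservation of the boundary stress tensor is equivalent to the full nonlinear Einstein equation. We assume no symmetry, smallness or analyticity.

## 1. Introduction

Let $\overline M^{n+1}$ be a manifold with boundary. Let $g$ be a metric on its interior $M$ which near $\partial M$ has the form
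$$
g=\frac{dx^2+\omega(x)}{x^2},\qquad \omega(x)=\omega_0+x^2\omega_2+x^3\omega_3+\cdots \tag{1}
$$
Here $x$ is a boundary defining function and $\bar g=x^2g$ is smooth on $\overline M$. We allow $\omega_0$ to be Riemannian or Lorentzian. If $Y$ is a spacelike minimal surface ending on a curve $\gamma\subset\partial M$, then
$$
\operatorname{Area}(Y\cap\{x>\epsilon\})=\epsilon^{-1}\operatorname{Length}(\gamma)+\mathcal A+O(\epsilon),
$$
and $\mathcal A$ is the **renormalized area** [GW].

Marx-Kuo [MK] showed that, in the Riemannian case, these numbers determine the conformal infinity and the Taylor series of $\omega(x)$. If $g$ is known to be Einstein, they therefore determine the coefficient that the field equation leaves free. We ask about the field equation itself. Which equation for the function $\gamma\mapsto\mathcal A$ says that $\mathrm{Ric}=-ng$?

### 1.1 Motivation

In the AdS/CFT correspondence, $\mathcal A$ computes Wilson loops and, when $n=3$, entanglement entropy [RT, HRT]. A central proposal of the subject is that the Einstein equation is the bulk expression of a law obeyed by entanglement.

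The linearized equation about anti-de Sitter space was obtained from the first law of entanglement in [LMV, F1], and the second order terms in [F2]. Lewkowycz and Parrikar [LP] give a physical argument on general backgrounds using modular Hamiltonians. Closest to our work are [Cz] and [dB], where the linearized Einstein equation becomes a wave equation for the entropies of round balls. A nonlinear version, Liouville's equation, is given in [dB] for two-dimensional field theories. A loop equation for minimal areas in anti-de Sitter space was studied by Polyakov and Rychkov [PR].

To our knowledge, no closed equation for the area functional has been shown equivalent to the nonlinear Einstein equation in four or more dimensions, where gravity has local degrees of freedom. We give one.

## 2. Statement of Results

A **minimal disc** is a smoothly embedded closed disc $\overline Y\subset\overline M$ such that:

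- $\overline Y$ meets $\partial M$ transversally, exactly along its boundary $\gamma$;
- $\bar g$ is positive definite on $\overline Y$;
- the interior $Y$ has zero mean curvature for $g$.

It is **nondegenerate** if it has no nonzero Jacobi field whose coordinate components are $O(x^2)$.

Using a tubular neighborhood, write the curves near $\gamma$ as graphs $\gamma_f$ of sections $f$ of $N_\gamma=T\partial M/T\gamma$. If $Y$ is nondegenerate, each $\gamma_f$ bounds a unique nearby minimal disc $Y_f$ (Proposition 5.1). Let $\mathcal A(f)$ be its renormalized area, and let $\Lambda$ be the Hessian:
$$
D^2\mathcal A(0)(f,f')=\int_\gamma\Lambda f\cdot f' .
$$

**Definition 2.1.** Let $z:\gamma\to S^1\subset\mathbb C$ be a diffeomorphism. Complex sections $f_\tau$ of $N_\gamma$, defined for large $\tau\in\mathbb C$, form an **exponential family with phase** $z$ if $e^{-\tau z}f_\tau$ and $e^{-\tau z}\Lambda f_\tau$ have complete asymptotic expansions in descending integer powers of $\tau$. The expansions are in $C^\infty(\gamma)$, uniformly in $\arg\tau$.

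A **Baker–Akhiezer frame** is an $(n-1)$-tuple $F_\tau$ of such families, with a common phase, such that
$$
F_\tau\sim z^{-1}e^{\tau z}F_0\left(1+c_1\tau^{-1}+c_2\tau^{-2}+\cdots\right).
$$
Here the $c_j$ are matrix functions, and $F_0$ is a complex frame whose determinant in a real frame has winding number zero. Orienting $\gamma$ by $z$, we set
$$
\mathcal T=2i\oint_\gamma\operatorname{tr}c_1\,dz .
$$

This definition uses only the operator $\Lambda$. It is unchanged if a differential operator is added to $\Lambda$.

**Theorem 2.2.** *Let $Y$ be a nondegenerate minimal disc, with $n\ge2$. Baker–Akhiezer frames exist, they all give the same number $\mathcal T$, and*
$$
\mathcal T+2n(\mathcal A+2\pi)=\int_Y\operatorname{tr}_Y(\mathrm{Ric}+ng)\,dA. \tag{2}
$$

So if $g$ is Einstein, the renormalized area is a universal function of its own Hessian:
$$
\boxed{\;\mathcal A=-2\pi-\frac{i}{n}\oint_\gamma\operatorname{tr}c_1\,dz\;} \tag{E}
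$$
For a hemisphere in hyperbolic space, $\Lambda$ acts on the $k$th Fourier mode by a multiple of $|k|(k^2-1)$. On frequencies $k\geq-1$ this is a differential operator. Hence $z^{-1}e^{\tau z}\,\mathrm{Id}$ is a Baker–Akhiezer frame, and (E) reads $\mathcal A=-2\pi$.

The next two theorems give the converse.

**Theorem 2.3.** *Let $Y$ be a nondegenerate minimal disc, with $n\ge3$. Equation* (E) *holds for all curves near $\gamma$ if and only if*
$$
\mathrm{Ric}+ng=\mathcal L_\xi g
$$
*near $\overline Y$, for a vector field $\xi$ that is smooth up to $\partial M$ and vanishes there.*

**Theorem 2.4.** *Suppose in addition that $g$ is Riemannian. Then $\mathrm{Ric}=-ng$ near $\overline Y$ if and only if* (E) *holds for all curves near $\gamma$ and, near $\gamma$,*
$$
\operatorname{div}_\omega\partial_x\omega-d\operatorname{tr}_\omega\partial_x\omega=O(x^n). \tag{W}
$$

Condition (W) involves only $\omega_0,\dots,\omega_n$. Its top order is the conservation law for the boundary stress tensor. That law also enters the linearized derivation in [F1].

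**Corollary 2.5.** *Let $g$ be Riemannian and $n\ge3$. Suppose that nondegenerate minimal discs pass through a dense subset of $M$. Then $g$ is Poincaré–Einstein if and only if* (W) *holds and* (E) *holds for every such disc.*

For every metric (1), such discs fill a neighborhood of infinity; see §8. In Lorentzian signature an energy condition replaces (W).

**Corollary 2.6.** *Let $n=3$, let $g$ be Lorentzian, and suppose that $\mathrm{Ric}-\frac12Rg-3g$ satisfies the dominant energy condition. Then every nondegenerate minimal disc satisfies*
$$
\mathcal T+6(\mathcal A+2\pi)\ge0 .
$$
*Equality holds for all curves near $\gamma$ if and only if $g$ is a vacuum solution near $\overline Y$.*

Finally, the Ricci flow induces a closed evolution equation for the area functional.

**Corollary 2.7.** *Let $g_t$ be a smooth family of metrics* (1) *with fixed $\omega_0$. Suppose that $\partial_tg=-2(\mathrm{Ric}+ng)+\mathcal L_Wg$, where $W$ is smooth on $\overline M$ and vanishes on $\partial M$. Then along nondegenerate minimal discs with fixed boundary,*
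$$
\partial_t\mathcal A=-\mathcal T-2n(\mathcal A+2\pi).
$$

**Remark.** We treat only two-dimensional discs and smooth compactifications. For odd $n$, including $n=3$, Einstein metrics have no logarithmic terms. For even $n\geq 4$ they may, and we do not cover that case. We also do not derive (E) from field theory. We identify the equation that such a derivation would have to produce.

The proof of Theorem 2.2 has two parts. The Gauss equation expresses the right side of (2) through $\mathcal A$ and the integrated trace of the potential in the Jacobi operator. Exponentially growing Jacobi fields then carry that integral to the boundary. For Theorem 2.3 we must find the kernel of the derivative of $\mathcal A$ with respect to the metric. Exponential weights show that a deformation in this kernel acts on Jacobi fields by a differential operator. We then show that this operator comes from a vector field on $M$.

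## 3. Background

### 3.1 The Jacobi operator and Gauss–Bonnet

Put $E=\mathrm{Ric}+ng$. The conformal change formula gives
$$
E=\mathrm{Ric}(\bar g)+(n-1)x^{-1}\bar\nabla^2x+x^{-1}(\bar\Delta x)\bar g .
$$
Since $\partial_x\omega=O(x)$, the tensor $E$ is smooth on $\overline M$. For the same reason, the curvature tensor of $g$ differs from that of constant curvature $-1$ by $O(x^2)$ in an orthonormal frame.

Let $N$ be the normal bundle of $\overline Y$, with the metric $\langle\cdot,\cdot\rangle$ and connection $\nabla$ induced by $\bar g$. Multiplication by $x$ identifies this structure with the one induced by $g$. The Jacobi operator is
$$
J=\Delta^\perp_Y+Q,\qquad Qv=\sum_i(R(v,e_i)e_i)^\perp+\sum_{i,j}g(A_{ij},v)A_{ij}.
$$
The second fundamental form $A$ is trace free, so it is $O(x)$ in an orthonormal frame. If $K$ is the Gauss curvature of $Y$, it follows that $x^{-2}(Q+2)$ and $x^{-2}(K+1)$ are smooth on $\overline Y$. The Gauss equation gives $\operatorname{tr}Q=\operatorname{tr}_Y\mathrm{Ric}-2K$, that is,
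$$
\operatorname{tr}(Q+2)=\operatorname{tr}_YE-2(K+1). \tag{3}
$$
By (7) below, the curve $Y\cap\{x=\epsilon\}$ has total geodesic curvature $\epsilon^{-1}\operatorname{Length}(\gamma)+O(\epsilon)$. Thus Gauss–Bonnet gives the formula of Alexakis and Mazzeo [AM]:
$$
\int_Y(K+1)\,dA=\mathcal A+2\pi. \tag{4}
$$

### 3.2 Background on inverse problems

Alexakis, Balehowsky and Nachman [ABN] recovered compact three-manifolds from minimal areas under geometric hypotheses. Cârstea, Liimatainen and Tzou [CLT] recovered individual minimal surfaces. With Lassas they then recovered foliated three-manifolds, and proved rigidity by comparison with a given Einstein metric [CLLT]. Integral-geometric approaches appear in [BLST, ALLS]. Bao, Cao, Fischetti and Keeler [BCFK] gave a physical argument for uniqueness in Lorentzian signature. These works address uniqueness of the metric, rather than an equation satisfied by the data.

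Several of our ideas have precedents.

- Identity (3) is used by Hamilton [Ha] to follow minimal surfaces under the Ricci flow. It is also reminiscent of Friedan's beta function [Fr].
- Reading the integral of a potential from a Baker–Akhiezer function is standard in soliton theory. Compare the treatment of the Willmore energy in [GS].
- Exponential solutions on surfaces are used in [GT], and in [CLT] to detect the conformal structure.
- Section 7.2 is modelled on Pólya's theorem on carriers of analytic functionals, and on the continuation of Green's functions in [LU].
- Section 7.4 is an infinitesimal form of Bäcklund's theorem on contact transformations. The advantage of codimension at least two was also observed in [BCFK].

## 4. Preliminaries and Notation

### 4.1 Graphs near the boundary

Write $\overline X$ for $\overline Y$ regarded as a parameter domain, and $X$ for its interior. We trivialize $N$ and describe nearby discs as graphs of functions $u:\overline X\to\mathbb R^{n-1}$. Near the boundary we use coordinates $(x,s,y)$, where $(s,y)$ are tubular coordinates about $\gamma$ in $\partial M$. There the graphs are $y=u(s,x)$. Let $h$ be the metric induced on a graph by $\bar g$.

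Put $T=\partial_s+u_s$, and let $\omega^\perp$ be the form induced by $\omega$ on the quotient by $T$. The area element is $x^{-2}\mathscr L\,ds\,dx$, where
$$
\mathscr L=|T|_\omega\big(1+\omega^\perp(u_x,u_x)\big)^{1/2}.
$$
Modulo tangent vectors, $x^{-2}$ times the mean curvature vector is
$$
\mathcal E(u)=h^{ij}u_{ij}-2x^{-1}u_x+R(x,s,u,\nabla u),
$$
where the smooth term $R$ collects the Christoffel symbols of $\bar g$. In particular, $u_x=0$ on $\gamma$ for a smooth minimal graph.

We have $\partial_x\omega=O(x)$ and $h^{xs}=O(u_x)$, while $h^{xx}-1$ and $h^{ss}-|T|^{-2}$ are $O(|u_x|^2)$. Hence
$$
\mathcal E(u)=u_{xx}-2x^{-1}u_x+\kappa(s,u,u_s,u_{ss})+\mathcal Q. \tag{5}
$$
Each term of $\mathcal Q$ is a smooth function of $(x,s,u,\nabla u,\nabla^2u)$ times a component of $x^2$, $xu_x$, $u_xu_x$ or $u_xu_{xs}$.

The linearization at a minimal disc is $Lv=x^{-1}J(v/x)$. By (5), near $\gamma$ it has the form
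$$
L=h^{ij}\partial_i\partial_j-2x^{-1}\partial_x+xB_1\partial_x+B_2\partial_s+B_3, \tag{6}
$$
with smooth coefficients satisfying
$$
h^{xx}=1+O(x^2),\qquad h^{xs}=O(x),\qquad \partial_x(h^{ss},B_2,B_3)=O(x). \tag{7}
$$
For a smooth section $V\sim\sum V_jx^j$, write $LV=R_{-1}x^{-1}+R_0+R_1x+O(x^2)$. Then
$$
R_{-1}=-2V_1,\qquad R_0=-2V_2+h^{ss}V_0''+B_2V_0'+B_3V_0,\qquad R_1=DR_{-1}, \tag{8}
$$
where $D=-\frac12h^{ss}\partial_s^2+(\text{lower order})$. From now on, a **Jacobi field** is a solution of $Lv=0$, possibly complex, that is smooth on $\overline X$.

### 4.2 Cauchy data

Let $\Pi(V)$ be the linearization of $\mathscr L_{u_x}$. If $V_1=0$, then $\Pi(V)=O(x)$. Let $\mathcal NV$ be minus its $x^2$ coefficient, times $ds$. Then
$$
\mathcal NV=-3|T|\,\omega^\perp(V_3,\cdot)\,ds+(\text{a first order operator applied to }V_0). \tag{9}
$$
We set
$$
CV=(V_0,\mathcal NV),\qquad \Omega\big((f,\nu),(f',\nu')\big)=\int_\gamma\nu\cdot f'-\nu'\cdot f .
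$$
Suppose that $LV$ and $LV'$ are $O(x^2)$. Green's formula on $\{x>\epsilon\}$ gives, in the limit,
$$
\Omega(CV,CV')=\int_X\big(\langle LV,V'\rangle-\langle V,LV'\rangle\big)\,x^{-2}dA_h. \tag{10}
$$
One of the two sections may be a distribution in the interior. The indicial roots of $L$ are $0$ and $3$. Therefore every Taylor coefficient of a smooth solution $v$ is obtained from $Cv$ by a differential operator on $\gamma$.

### 4.3 Removing the singular coefficient

An operator is of **Laplace type** if its principal part is $h^{ij}\partial_i\partial_j$ times the identity and its coefficients are smooth on $\overline X$. For a Jacobi field $v$, let $\mathbf v$ be its $1$-jet, written near $\gamma$ in the components
$$
\mathbf v=(v,r,a)=(v,\;v_s,\;x^{-1}v_x).
$$
It is a smooth section of a vector bundle over $\overline X$.

**Lemma 4.1.** *There is an operator $P$ of Laplace type with $P\mathbf v=0$ for every Jacobi field $v$. It depends smoothly on parameters. The values $(\mathbf v,\partial_x\mathbf v)|_\gamma$ are obtained from $Cv$ by a differential operator.*

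*Proof.* Near $\gamma$ we have $v_{xx}=a+xa_x$, $v_{xs}=xa_s$ and $v_{ss}=r_s$. So the second derivatives of $v$ are first order in $\mathbf v$. The equation $Lv=0$ reads
$$
h^{ij}v_{ij}=2a-x^2B_1a-B_2r-B_3v .
$$
Applying $\partial_s$ gives an equation of the required form for $r$. Applying $x^{-1}\partial_x$ gives
$$
h^{ij}a_{ij}+2x^{-1}(h^{xx}-1)a_x+2x^{-1}h^{xs}a_s+x^{-1}(\partial_xh^{ij})v_{ij}=-x^{-1}\partial_x\big(x^2B_1a+B_2r+B_3v\big).
$$
By (7), every term after the first is first order in $\mathbf v$ with smooth coefficients. Away from $\gamma$, differentiating $Lv=0$ gives such a system for the $1$-jet. We combine the two systems by a partition of unity. The last assertion follows from §4.2. ∎

### 4.4 Exponential weights

Write $\langle\tau\rangle=1+|\tau|$. A family of smooth sections is **tempered** if each of its $C^k$ norms is bounded by a power of $\langle\tau\rangle$. It is **negligible** if each of these norms is $O(\langle\tau\rangle^{-\infty})$. The following lemma is proved in §9.1.

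**Lemma 4.2.** *Let $P$ be of Laplace type, and let $Z\in C^\infty(\overline X)$ be a complex harmonic function.*

*(a) For each $k$ there are $m$ and $C$ such that every smooth solution of $Pw=0$ satisfies*
$$
\|e^{-\tau Z}w\|_{C^k(\overline X)}\le C\langle\tau\rangle^m\|e^{-\tau Z}(w,\partial_xw)\|_{C^m(\gamma)}.
$$

*(b) Let $\ell$ be integration against a smooth section $\psi$, or evaluation of a component at a point $p\in X$. There are smooth kernels $q_\tau$ on $\gamma$ such that*
$$
\ell(e^{-\tau Z}w)=\int_\gamma q_\tau\cdot e^{-\tau Z}(w,\partial_xw)\qquad\text{whenever }Pw=0 .
$$
*Moreover $\|q_\tau\|_{C^k}$ is at most $C\langle\tau\rangle^m\|\psi\|_{C^m}$, respectively $C_p\langle\tau\rangle^m$, where $m$ depends only on $k$.*

## 5. Existence of nearby minimal discs

**Proposition 5.1.** *Let $Y$ be nondegenerate. For small smooth $f$, the curve $\gamma_f$ bounds a unique nearby minimal disc $Y_f$, which is nondegenerate. It depends smoothly, up to the boundary, on any finitely many parameters on which $f$ and $\bar g$ depend smoothly. For $\psi\in C_c^\infty(X)$, the equation $Lv=\psi$ has a solution $v\in x^2C^\infty(\overline X)$.*

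*Proof.* The argument follows those of [AM, MK2]. Let $C_0^{k,\alpha}$ be the Hölder spaces of the complete metric $x^{-2}h$, and put
$$
\mathcal X=x^2C_0^{2,\alpha},\qquad \mathcal Y=C_0^{0,\alpha}.
$$
Let $u^0$ describe $Y$, and let $\chi(x)$ be a cutoff equal to $1$ near $0$. The map $(f,w)\mapsto\mathcal E(u^0+\chi f+w)$ is smooth from a neighborhood of $0$ in $C^3(\gamma)\times\mathcal X$ to $\mathcal Y$. Its derivative in $w$ is $L$.

Let $\Delta_0$ be the Laplacian of $x^{-2}h$, acting on components. For small $\epsilon$, the function $\min(x,\epsilon)$ is a barrier for $\Delta_0-2$. The maximum principle and Schauder estimates then show, as in [GL], that
$$
x^{-1}(\Delta_0-2)x^{-1}:\mathcal X\to\mathcal Y
$$
is invertible. Its difference from $L$ maps $\mathcal X$ boundedly into $xC_0^{1,\alpha}$, so it is compact. Thus $L$ has index zero, and it is invertible by nondegeneracy. The implicit function theorem gives $w\in\mathcal X$, depending smoothly on parameters. Invertibility persists at nearby solutions.

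It remains to prove boundary regularity. Since $\partial_s$ commutes with $x^{-1}\partial_x$, the cut-off difference quotients of $w$ in $s$ solve linear equations whose operators are close to $L$ and whose right sides are bounded in $\mathcal Y$. By induction, all derivatives of $w$ in $s$ and in the parameters lie in $\mathcal X$. Interior Schauder estimates allow any number of further derivatives $x\partial_x$.

Write $O^*(x^k)$ for an estimate that is stable under all these derivatives. By (5),
$$
x^2\partial_x(x^{-2}u_x)=-\kappa(s,f,f',f'')+O^*(x^2).
$$
Integration gives $u=f+\frac12\kappa x^2+u_3x^3+O^*(x^4)$. If $u$ is a polynomial in $x$ modulo $O^*(x^k)$, with $k\ge4$, then so is the right side, and it has no linear term. Another integration improves $k$ to $k+2$. Hence $u$ is smooth up to $\gamma$.

For the last assertion, solve $\mathcal E(u)=t\psi$ in the same way and differentiate at $t=0$. ∎

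Differentiating $Y_{tf}$ in $t$ gives the unique Jacobi field $v_f$ with boundary value $f$. The first variation of the area of $\{x>\epsilon\}$ is
$$
-\int_{x=\epsilon}x^{-2}\mathscr L_{u_x}\cdot\partial_tu\,ds .
$$
Taking the finite part and differentiating once more, we obtain $\Lambda f=\mathcal Nv_f$. Since $\Lambda$ is symmetric, we have the following property:
$$
\text{a smooth pair }K\text{ equals }Cv\text{ for a Jacobi field }v\iff\Omega(K,Cv')=0\text{ for all Jacobi fields }v'. \tag{11}
$$

Choose a conformal diffeomorphism $z$ from $(\overline X,h)$ onto the closed unit disc. Write $\partial=\partial_z$ and $\bar\partial=\partial_{\bar z}$. In the interior, the equation $Lv=0$ expresses all derivatives of $v$ through $v$, $\partial^jv$ and $\bar\partial^jv$.

**Lemma 5.2.** *For $p\in X$ and any $k$, the values $(v,\partial^jv,\bar\partial^jv)_{1\le j\le k}$ of a complex Jacobi field at $p$ can be prescribed arbitrarily.*

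*Proof.* Let $\ell$ be a linear combination of these values that annihilates all Jacobi fields. Regard $\ell$ as a distribution supported at $p$. A local parametrix and Proposition 5.1 give a solution of $Lw=\ell$ that is smooth away from $p$ and vanishes on $\gamma$.

By (10), $Cw=0$. Lemma 4.1 and unique continuation show that $w$ is supported at $p$. If $w\ne0$, then $\ell$ has order at least two and its leading symbol is divisible by that of $\partial\bar\partial$. The form of $\ell$ excludes this. So $\ell=0$. ∎

## 6. Proof of Theorem 2.2

In this section we construct Baker–Akhiezer frames, prove (2) for them, and show that every other frame gives the same number. We take $s$ to be arclength on $\gamma$. Put
$$
\rho=\tfrac12(1-|z|^2),\qquad \lambda=(x/\rho)|_\gamma .
$$

The metric of $Y$ is $e^{2w}\rho^{-2}|dz|^2$, with $w$ smooth on $\overline X$, and its curvature is
$$
K=-e^{-2w}(1+\rho^2\Delta w). \tag{12}
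$$
Since $K+1=O(\rho^2)$, we have $w=O(\rho^2)$. It follows that $J=4e^{-2w}\rho^2\mathcal J$, where
$$
\mathcal J=\nabla_z\nabla_{\bar z}-\frac1{2\rho^2}+W,\qquad 4W=\frac{e^{2w}(Q+2)-2(e^{2w}-1)}{\rho^2}-2[\nabla_z,\nabla_{\bar z}].
$$
The endomorphism $W$ is smooth on $\overline X$, and the curvature term is trace free.

Let $dm$ be Lebesgue measure. We have $\int\Delta w\,dm=0$, so (12) gives $\int(e^{2w}-1)\rho^{-2}dm=\int_Y(K+1)\,dA$. By (3) and (4),
$$
4\int\operatorname{tr}W\,dm=\int_Y\operatorname{tr}_YE\,dA-2n(\mathcal A+2\pi). \tag{13}
$$

We call a section $a$ of $N\otimes\mathbb C$ holomorphic if $\nabla_{\bar z}a=0$. A smooth holomorphic frame exists on the closed disc. Consequently, $\nabla_{\bar z}a=\psi$ has a smooth solution for every smooth $\psi$.

### 6.1 Construction of exponential families

**Lemma 6.1.** *Let $a_0$ be a smooth holomorphic section. There are $a_j\in\rho^{-1}C^\infty(\overline X)$ satisfying*
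$$
\nabla_{\bar z}a_{j+1}=-\mathcal Ja_j\qquad(j\ge0), \tag{14}
$$
*and Jacobi fields $v_\tau$ whose boundary values form an exponential family with*
$$
v_\tau|_\gamma\sim e^{\tau z}\sum_{j\ge1}\tau^{1-j}(xa_j)|_\gamma .
$$

*Proof.* Suppose that $a_0,\dots,a_j$ have been found. Put $V=xe^{\tau z}\sum_{i\le j}\tau^{1-i}a_i$. Then
$$
LV=e^{\tau z}\tau^{1-j}c\,\mathcal Ja_j,
$$
where $c$ is $x$ times a smooth positive function. Since $V$ is smooth, $\mathcal Ja_j\in\rho^{-2}C^\infty$.

For smooth $b$ we have $\nabla_{\bar z}(b/\rho)=zb/(2\rho^2)+O(\rho^{-1})$. So we can choose $a'\in\rho^{-1}C^\infty$ for which $\psi=c(\nabla_{\bar z}a'+\mathcal Ja_j)$ is smooth. Then
$$
L\big(V+xe^{\tau z}\tau^{-j}a'\big)=e^{\tau z}\big(\tau^{1-j}\psi+\tau^{-j}\psi'\big),\qquad \psi'=c\,\mathcal Ja'\in x^{-1}C^\infty .
$$
Apply the identity $R_1=DR_{-1}$ from (8), and compare the coefficients of $\tau^{2-j}$. On $\gamma$ this gives
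$$
z_x\psi+\tfrac12z_x^2\,(x\psi')=-\tfrac12z_s^2\,(x\psi').
$$
There $z_x^2+z_s^2=0$ and $z_x\ne0$, so $\psi|_\gamma=0$. Thus $\nabla_{\bar z}a'+\mathcal Ja_j$ is smooth, and a smooth correction of $a'$ solves (14).

Let $V_\tau$ be $e^{\tau z}$ times a Borel sum of $x\sum\tau^{1-j}a_j$. Then $xe^{-\tau z}LV_\tau$ is negligible. By adding $e^{\tau z}\chi(xb_1+x^2b_2)$, with negligible $b_1$ and $b_2$, we arrange that $R_{-1}=R_0=0$. Then $R_1=0$ by (8), so $x^{-2}e^{-\tau z}LV_\tau$ is smooth and negligible.

Apply Lemma 4.2(b), with $Z=-z$, to the right side of (10). Then use Lemma 4.1 and integrate by parts along $\gamma$. We obtain a pair $K_\tau$, with $e^{-\tau z}K_\tau$ negligible, such that
$$
\Omega(CV_\tau,Cv)=\Omega(K_\tau,Cv)\qquad\text{for all Jacobi fields }v .
$$
By (11), $CV_\tau-K_\tau=Cv_\tau$ for a Jacobi field $v_\tau$. Both components of $e^{-\tau z}Cv_\tau$ have complete expansions. ∎

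### 6.2 The first two coefficients

Since $\bar\partial(\bar z/\rho)=1/(2\rho^2)$, equation (14) for $j=0$ gives
$$
a_1=\frac{\bar z}{\rho}a_0+b,\qquad \nabla_{\bar z}b=-Wa_0,
$$
with $b$ smooth. In $\mathcal Ja_1$ the terms of order $\rho^{-3}$ cancel, and
$$
\mathcal Ja_1=\frac{\nabla_za_0-b}{2\rho^2}+O(\rho^{-1}).
$$
Hence $\rho a_2=\bar z(b-\nabla_za_0)$ on $\gamma$, and
$$
v_\tau|_\gamma\sim z^{-1}e^{\tau z}\lambda\big(a_0+\tau^{-1}(b-\nabla_za_0)+\cdots\big).
$$

Now let $a_0$ be a holomorphic frame, and apply this to each of its members. The line bundle $\det N$ has a real parallel section. Relative to it, $\det a_0$ is a holomorphic function without zeros. So we have a Baker–Akhiezer frame, with
$$
c_1=a_0^{-1}(b-\nabla_za_0).
$$
The function $\operatorname{tr}(a_0^{-1}\nabla_za_0)=\partial\log\det a_0$ is holomorphic. By Stokes' theorem,
$$
\mathcal T=2i\oint\operatorname{tr}(a_0^{-1}b)\,dz=-4\int\bar\partial\operatorname{tr}(a_0^{-1}b)\,dm=4\int\operatorname{tr}W\,dm .
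$$
Together with (13), this proves (2) for the frames just constructed.

### 6.3 Independence of the frame

**Lemma 6.2.** *Suppose that the boundary values of Jacobi fields $v_\tau$ form an exponential family with phase $\zeta$, and that $v_\tau|_\gamma=\zeta^{-1}e^{\tau\zeta}(f_0+O(\tau^{-1}))$.*

*(i) If $f_0$ is nowhere zero, then $\zeta$ extends to a conformal diffeomorphism of $\overline X$ onto the closed unit disc.*

*(ii) If $\zeta=z|_\gamma$, then $f_0/\lambda$ extends to a smooth holomorphic section.*

*Proof.* Let $Z$ be the harmonic extension of $\zeta$. By Lemmas 4.1 and 4.2(a), the family $e^{-\tau Z}\mathbf v_\tau$ is tempered, and
$$
e^{-\tau\zeta}(\mathbf v_\tau,\tau^{-1}\partial_x\mathbf v_\tau)|_\gamma
$$
has a complete expansion. On an arc $I$, let $\tau^m(F,G)$ be its first term that is not identically zero, if there is one. For either choice of sign, we claim:
$$
\text{if }Z_x\ne\pm i\zeta_s\text{ at }s_0,\text{ then }G=\mp i\zeta_sF\text{ on every short arc }I\ni s_0. \tag{15}
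$$

To prove this, extend $\zeta$ to a smooth function $Z^\pm$ with $Z^\pm_x=\pm i\zeta_s$ on $\gamma$ and $h(dZ^\pm,dZ^\pm)=O(x^\infty)$. Restrict $\tau$ to a ray on which
$$
\operatorname{Re}\tau(Z^\pm-Z)\ge c|\tau|x\qquad\text{on }I\times[0,\delta],
$$
with $c>0$. The transport equations for the transpose $P^t$ and the phase $-Z^\pm$ can be solved in Taylor series in $x$, because $Z^\pm_x\neq0$.

Given $\sigma_0\in C_c^\infty(I)$ and an integer $l$, we thus obtain $\sigma=\sum_{j\le l}\tau^{-j}\sigma_j$, supported in $I\times[0,\delta)$, with the prescribed leading boundary value and with
$$
e^{\tau Z^\pm}P^t(e^{-\tau Z^\pm}\sigma)=O(|\tau|^2x^\infty)+O(|\tau|^{1-l}).
$$
Apply Green's formula to $\mathbf v_\tau$ and $e^{-\tau Z^\pm}\sigma$. For large $l$ the interior term is $O(|\tau|^m)$. Up to sign, the boundary term is
$$
\tau^{m+1}\int_I\sigma_0\cdot(G\pm i\zeta_sF)\,ds+O(|\tau|^m).
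$$
Since $\sigma_0$ is arbitrary, (15) follows.

In case (i), the expansion is nontrivial on every arc. The conclusion of (15) cannot hold for both signs, as it would force $F=G=0$. So at each point $Z_x=i\zeta_s$ or $Z_x=-i\zeta_s$. The sign is constant because $\zeta_s\neq 0$. Hence $\partial Z$ or $\bar\partial Z$ vanishes on $\gamma$, and therefore on $\overline X$. The argument principle proves (i).

In case (ii), (15) gives $G=z_xF$ on each short arc. By (8), the values of $e^{-\tau z}\mathbf v_\tau$ on $\gamma$ are $O(\tau^2)$, so $m\le2$. The $\tau^2$ coefficient of the third component $a$ is $z_s^2z^{-1}f_0$. Since $a_x=3v_3$ on $\gamma$, equation (9) gives
$$
\mathcal Nv_\tau=-e^{\tau z}\big(\tau^3z_xz_s^2z^{-1}\langle f_0,\cdot\rangle\,ds+O(\tau^2)\big).
$$
The same formula applies to the family $v'_\tau$ of Lemma 6.1 with any holomorphic amplitude $a_0$. Now $\Omega(Cv_\tau,Cv'_{-\tau})=0$. Using $z_x=-z/\lambda$ and $ds=\lambda|dz|$, the coefficient of $\tau^3$ in this identity becomes
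$$
\oint\langle f_0/\lambda,a_0\rangle\,dz=0\qquad\text{for all holomorphic }a_0 .
$$
In a holomorphic frame, this says that the negative Fourier coefficients of $f_0/\lambda$ vanish. ∎

Let $F_\tau$ be any Baker–Akhiezer frame. By (i), we may take its phase as our coordinate $z$. By (ii), $F_0=\lambda a_0$ with $a_0$ holomorphic. The winding condition shows that $\det a_0$ has no zeros.

Let $F'_\tau$ be the frame built from $a_0$ in §6.2. Applying (ii) to $\tau(F_\tau-F'_\tau)$ shows that $c_1-c_1'$ extends holomorphically. So the two frames give the same $\mathcal T$. This proves Theorem 2.2. ∎

## 7. Proof of Theorem 2.3

By Theorem 2.2, we must show that
$$
\int_{Y_f}\operatorname{tr}_{Y_f}E\,dA=0\qquad\text{for all small }f \tag{16}
$$
if and only if $E=\mathcal L_\xi g$ near $\overline Y$, with $\xi$ smooth and zero on $\partial M$.

### 7.1 Reduction to a deformation of the metric

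If $\xi=x^k(\alpha\partial_x+\beta)+O(x^{k+1})$, with $k\ge1$ and $\beta$ tangential, then
$$
x^2\mathcal L_\xi g=x^{k-1}\big(2(k-1)\alpha\,dx^2+2k\,dx\cdot\beta^\flat-2\alpha\,\omega_0\big)+O(x^k). \tag{17}
$$
So if $\xi$ vanishes on $\partial M$ and $\mathcal L_\xi g$ is smooth on $\overline M$, then $\xi=O(x^3)$. The divergence theorem on a minimal disc then gives $\int\operatorname{tr}_Y\mathcal L_\xi g\,dA=0$. This proves the "if" direction.

Conversely, assume (16). Near $\partial M$, solve
$$
\partial_x(\alpha/x)=-\tfrac12xE_{xx},\qquad \omega_{ab}\,\partial_x\beta^b=-x^2E_{xa}-\partial_a\alpha,
$$
with $\alpha$ and $\beta$ of order $x^3$. Extend $\xi_0=\alpha\partial_x+\beta$ to the interior. The tensor $\dot g=E+\mathcal L_{\xi_0}g$ is smooth on $\overline M$, and $\dot g(\partial_x,\cdot)=0$ near $\partial M$. Hence $g_\varepsilon=g+\varepsilon\dot g$ has the form (1) near $\overline Y$.

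A dot will denote $\partial_\varepsilon$ at $\varepsilon=0$, with the boundary curve fixed. Since $\dot u=O(x^2)$, the first variation has no boundary term, and
$$
\dot{\mathcal A}(f)=\tfrac12\int_{Y_f}\operatorname{tr}_{Y_f}\dot g\,dA. \tag{18}
$$
This vanishes by (16). So $\dot\Lambda=0$ at every small $f$. It remains to show that $\dot g$ is a Lie derivative.

### 7.2 The variation of a Jacobi field is local

Fix one disc $Y_f$. For a Jacobi field $v$, let $v_\varepsilon$ be the Jacobi field for $g_\varepsilon$ with the same boundary value.

**Lemma 7.1.** *There are an integer $k$ and smooth matrices $b_j$ on $X$ such that every Jacobi field satisfies*
$$
\dot v=b_0v+\sum_{j=1}^k\big(b_j\partial^jv+\bar b_j\bar\partial^jv\big). \tag{19}
$$

*Proof.* We have $P\dot{\mathbf v}=-\dot P\mathbf v$. Hence $(\mathbf v,\partial\mathbf v,\bar\partial\mathbf v,\dot{\mathbf v})$ solves a system of Laplace type. Because $\dot\Lambda=0$, its boundary values and normal derivatives are obtained from $Cv$ by a differential operator.

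Fix $p\in X$, and let $\ell(v)$ be a component of $\dot v(p)$. Lemma 4.2(b) gives smooth pairs $K_\tau$, for $\tau\in\mathbb C$, such that
$$
\ell(v)=\Omega(K_\tau,Cv),\qquad e^{\tau(z-z(p))}K_\tau\ \text{ is tempered}.
$$
By (11), $K_\tau-K_0=Cw_\tau$ for a Jacobi field $w_\tau$. If $|\tau-\tau'|\le1$, Lemma 4.2(a) gives
$$
|\nabla^j(w_\tau-w_{\tau'})(q)|\le C\langle\tau\rangle^{m}e^{-\operatorname{Re}\tau(z(q)-z(p))},\qquad q\in\overline X. \tag{20}
$$
The exponent $m$ depends on $j$ but not on $p$.

Let $q\ne p$. Summing (20) shows that $w_\tau$ converges smoothly near $q$ along every ray on which $\operatorname{Re}\tau(z(q)-z(p))>0$. Two such rays give the same limit. Indeed, their points of modulus $R$ are joined by a segment of length at most $2R$, on which (20) is exponentially small in $R$.

We obtain a solution $w$ of $Lw=0$ that is smooth on $\overline X\setminus\{p\}$. Near a point of $\gamma$, the pair $K_\tau$ tends to zero along the same rays. Therefore $Cw=-K_0$. Choosing the ray of fastest decay, we also get
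$$
|w(q)|\le C\sum_{j\ge0}\langle j\rangle^me^{-j|z(q)-z(p)|}\le C'|z(q)-z(p)|^{-m-1}.
$$
So $w$ extends across $p$ as a distribution, of order bounded independently of $p$. The distribution $Lw$ is supported at $p$, and (10) gives
$$
\ell(v)=-\Omega(Cw,Cv)=-(Lw)(v).
$$
Eliminating mixed derivatives gives an expression of the form (19). By Lemma 5.2, its coefficients are unique and smooth. The coefficients of $\partial^j$ and $\bar\partial^j$ are conjugate because $v\mapsto\dot v$ is real. ∎

### 7.3 The operator comes from a vector field on the disc

We show in §9.2 that $b_j\to0$ at $\gamma$ for every $j\ge1$.

Divide $L$ by a positive function so that
$$
L=\partial\bar\partial+B\partial+\bar B\bar\partial+B'.
$$
By (6), $B$ is a singular scalar plus a matrix $B_0$ that is smooth on $\overline X$. On Jacobi fields,
$$
\dot Lv=\mu\,\partial^2v+\bar\mu\,\bar\partial^2v+(\text{terms of order at most one}),
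$$
where the scalar $\mu\in C^\infty(\overline X)$ is the variation of the conformal structure of $h$.

Substitute (19) into $L\dot v=-\dot Lv$. By Lemma 5.2, we may compare the coefficients of $\partial^{k+1}v$. This gives
$$
\bar\partial b_k+[B_0,b_k]=\begin{cases}0,&k\ge2,\\-\mu\,\mathrm{Id},&k=1.\end{cases}
$$
Choose a smooth invertible matrix $G$ on $\overline X$ with $\bar\partial G=GB_0$. If $k\ge2$, then $Gb_kG^{-1}$ is holomorphic and vanishes on $\gamma$, so $b_k=0$. We may therefore take $k=1$. The same argument shows that the trace-free part of $b_1$ vanishes.

Thus $b_1=b\,\mathrm{Id}$, where $\bar\partial b=-\mu$ and $b|_\gamma=0$. The function $b$ solves a Dirichlet problem with smooth data. So it is smooth on $\overline X$ and depends smoothly on parameters. For the real vector field $\Xi=b\partial+\bar b\bar\partial$, we have
$$
\dot v=\partial_\Xi v+b_0v,\qquad \Xi|_\gamma=0,\qquad \dot h-\mathcal L_\Xi h\ \text{ is a multiple of }h. \tag{21}
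$$
The last assertion is the equation $\bar\partial b=-\mu$.

### 7.4 The vector field on $M$

The sections $\mathbf v$ span every fiber of their bundle. In the interior this follows from Lemma 5.2. On $\gamma$ it follows from (8), since $\mathbf v=(f,f',h^{ss}f''+\cdots)$ there. By compactness, the boundary values in a finite-dimensional space $\mathfrak f$ already span.

Let $u(t,p)$ describe $Y_t$, for small $t\in\mathfrak f$. Then $\pi(t,p)=(p,u(t,p))$ is a submersion onto a neighborhood $U$ of $\overline Y$ in $\overline M$. After shrinking its domain about $\{0\}\times\overline X$, its fibers are connected. At each interior point of $U$, the tangent planes of the discs through that point fill an open subset of the Grassmannian.

Apply (21) to each $Y_t$. Writing $d_t$ for the exterior derivative in $t$, we get
$$
d_t\dot u=\Xi^i\,d_t(\partial_iu)+b_0\,d_tu .
$$
A second application of $d_t$ gives
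$$
d_t\Xi^i\wedge d_t(\partial_iu)+d_tb_0\wedge d_tu=0. \tag{22}
$$

Fix an interior point $(t,p)$. Identify vectors in $\mathfrak f$ with their Jacobi fields, and let $\mathfrak f_0$ consist of those that vanish at $p$. Put $H(v)=d_t\Xi(v)\in T_pX$. By (22),
$$
dv'(H(v))=dv(H(v'))\qquad(v,v'\in\mathfrak f_0).
$$
The map $v\mapsto dv(p)$ sends $\mathfrak f_0$ onto $\operatorname{Hom}(T_pX,\mathbb R^{n-1})$.

Suppose that $dv(p)$ takes values in a line $\mathbb Re$. Since $n\ge3$, there is a vector $e'$ independent of $e$. Take $dv'(p)=\vartheta\otimes e'$, with $\vartheta$ an arbitrary covector. Then $\vartheta(H(v))e'\in\mathbb Re$, so $H(v)=0$. Such $v$ span $\mathfrak f_0$, and hence $H=0$ on $\mathfrak f_0$.

Consider the vector field
$$
(-\Xi,\;\dot u-\partial_\Xi u)
$$
along $\pi$. Its derivative in a direction $v\in\mathfrak f_0$ is $(-H(v),-\partial_{H(v)}u+b_0v(p))=0$. So it is constant on the fibers of $\pi$. It therefore descends to a smooth vector field $\xi_1$ on $U$, which vanishes on $\partial M$.

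To first order in $\varepsilon$, the flow of $\xi_1$ carries each $Y_t$ to the corresponding $g_\varepsilon$-minimal disc. By (21), it does so conformally. Thus $S=\dot g+\mathcal L_{\xi_1}g$ restricts to a multiple of $g$ on an open set of spacelike planes at each point.

Fix one of these planes, spanned by $e_1$ and $e_2$. The ratio $S(e,e)/g(e,e)$ equals $S(e_2,e_2)/g(e_2,e_2)$ for every $e$ near $e_1$. It follows that $S=2\phi g$ for a function $\phi$.

Each $Y_t$ remains minimal to first order for $g+\varepsilon S$, so $\nabla\phi$ is tangent to it. An open set of planes has no common nonzero vector, so $\phi$ is constant. By (17), the $dx^2$ coefficient of $x^2S$ vanishes on $\partial M$. Hence $\phi=0$, and
$$
E=-\mathcal L_{\xi_0+\xi_1}g .
$$
This proves Theorem 2.3. ∎

## 8. Applications

*Proof of Theorem 2.4.* By the Codazzi equation, the left side of (W) is $2E(\partial_x,\cdot)$ restricted to $T\partial M$. So an Einstein metric satisfies (W), and it satisfies (E) by Theorem 2.2.

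Conversely, Theorem 2.3 gives $E=\mathcal L_\xi g$ on a connected neighborhood $U$ of $\overline Y$. The contracted Bianchi identity becomes
$$
\Delta\xi+\mathrm{Ric}(\xi)=0. \tag{23}
$$
Suppose that $\xi$ does not vanish to infinite order on $U\cap\partial M$. Let $x^{j+1}(\alpha\partial_x+\beta)$, with $j\ge0$, be its first nonzero Taylor term. The leading term of (23) gives
$$
(j^2-nj-2n)\alpha=0,\qquad (j-n-1)(j+1)\beta=0 .
$$
For $n\ge2$, the number $n^2+8n$ is not a square. So $\alpha=0$ and $j=n+1$. Then (17) gives
$$
E(\partial_x,\cdot)|_{T\partial M}=(n+2)x^{n-1}\beta^\flat+O(x^n),
$$
and (W) forces $\beta=0$. This is a contradiction.

We now use Mazzeo's unique continuation theorem [Ma]. It says that a solution of a system $\Delta\xi=O(|\xi|+|\nabla\xi|)$ on a conformally compact Riemannian manifold, which vanishes to infinite order on an open part of the boundary, vanishes near that part. Interior unique continuation then gives $\xi=0$ on $U$. ∎

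Corollary 2.5 follows by applying Theorem 2.4 to each disc.

*Proof of Corollary 2.6.* Let $T=\mathrm{Ric}-\frac12Rg-3g$. Let $e_0,e_1$ be an orthonormal basis for the normal space of a spacelike plane $\Sigma$, with $e_0$ timelike. Then
$$
\operatorname{tr}_\Sigma E=T(e_0+e_1,e_0-e_1)\ge0,
$$
and (2) gives the inequality.

Suppose that equality holds for all nearby curves. By §7.4, $\operatorname{tr}_\Sigma E=0$ on an open set of planes at each point near $\overline Y$. This trace is a rational function of $\Sigma$, so it vanishes on all nondegenerate planes. In dimension at least three, this forces $E=0$. The converse is (2). ∎

*Proof of Corollary 2.7.* The tensor $\partial_tg$ is smooth on $\overline M$, and hence so is $\mathcal L_Wg$. By §7.1, the latter contributes nothing to (18). So $\partial_t\mathcal A=-\int_Y\operatorname{tr}_YE\,dA$, and we apply (2). ∎

**Remark.** Nondegenerate discs always exist near infinity. As in [MK], dilate $g$ about a boundary point by a factor $\delta^{-1}$. The resulting metrics have the form (1), depend smoothly on $\delta\ge0$, and have constant curvature at $\delta=0$. A hemisphere in the limit has $J=\Delta-2$, so it is nondegenerate. By Proposition 5.1 it persists for small $\delta$. By the submersion property in §7.4, its perturbations cover a fixed neighborhood of its apex. Such discs therefore fill a neighborhood of $\partial M$.

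## 9. Appendix

### 9.1 Proof of Lemma 4.2

Trivialize the bundle and divide $P$ by a positive function. Then $P=4\partial\bar\partial+(\text{terms of order at most one})$ on the closed disc. Put
$$
\varphi=-\operatorname{Re}\tau Z+A|z|^2,
$$
with $A$ a constant. For $w$ vanishing on $\gamma$, integration by parts gives Hörmander's inequalities [Hö]
$$
\|e^\varphi\bar\partial w\|_{L^2}^2\ge2A\|e^\varphi w\|_{L^2}^2,\qquad \|e^\varphi\partial w\|_{L^2}^2\ge2A\|e^\varphi w\|_{L^2}^2 .
$$
For $w\in H_0^2$, apply these to $w$, $\partial w$ and $\bar\partial w$. A fixed large $A$ absorbs the lower order terms of $P$, uniformly in $\tau$. Writing $P_\tau=e^{-\tau Z}Pe^{\tau Z}$, we obtain
$$
\|V\|_{H^1}\le C\langle\tau\rangle\|P_\tau V\|_{L^2}\qquad(V\in H_0^2).
$$

The operator $P_\tau-P$ has order one, and its coefficients are $O(\langle\tau\rangle^2)$ in every $C^k$. Iterating the elliptic estimate for the Dirichlet problem gives
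$$
\|V\|_{H^{k+2}}\le C\langle\tau\rangle^m\|P_\tau V\|_{H^k}\qquad(V\in H_0^2\cap H^{k+2}). \tag{24}
$$
For (a), subtract from $e^{-\tau Z}w$ an extension of its boundary value and normal derivative, using a fixed linear extension operator. Then apply (24) and the Sobolev embedding.

For (b), note that $\ell$ is continuous on $H_0^2$. By (24) and the Riesz representation theorem, there is $V\in H_0^2$ with
$$
\ell(V')=(P_\tau V',P_\tau V)_{L^2}\qquad(V'\in H_0^2),
$$
and $\|V\|_{H^2}$ is polynomially bounded in $\tau$.

This is the clamped boundary problem for $P_\tau^*P_\tau$, whose principal part is the bi-Laplacian. Iterating its elliptic estimates gives polynomial bounds for all derivatives of $V$ up to $\gamma$. In the case of point evaluation, the bounds hold away from $p$, and only the constants depend on $p$. The section $G=P_\tau V$ satisfies $P_\tau^*G=\ell$. Green's formula for $G$ and $e^{-\tau Z}w$ gives the required kernels. ∎

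### 9.2 Boundary values of the coefficients in (19)

Near $\gamma$, use the holomorphic coordinate $\theta+i\eta=-i\log z$. By (6) and (7), $L$ is a positive multiple of
$$
\partial_\theta^2+\partial_\eta^2-2\eta^{-1}\partial_\eta
$$
plus a smooth operator of order one. The displayed model operator annihilates
$$
U_m=e^{im\theta}(1+|m|\eta)e^{-|m|\eta},\qquad m\in\mathbb Z\setminus\{0\}.
$$
Let $v_m$ be the Jacobi field with boundary value $e^{im\theta}e$, for a constant vector $e$. The norm of $L(\chi U_me)$ in each $C_0^{k,\alpha}$ is $O(|m|)$. Since $L:\mathcal X\to\mathcal Y$ is invertible, Schauder estimates give
$$
\|v_m-\chi U_me\|_{x^2C_0^{k,\alpha}}=O(|m|). \tag{25}
$$
The singular term of $L$ does not depend on $\varepsilon$, so $\dot L$ has smooth coefficients. Hence
$$
\|\dot v_m\|_{\mathcal X}=\|L^{-1}\dot Lv_m\|_{\mathcal X}=O(m^2). \tag{26}
$$

At a point $(\theta,\eta)$ with $\eta$ small, put $l=\lceil1/\eta\rceil$ and consider $v_{lm}$ for fixed $m$. In this paragraph and the next, $\partial$ and $\bar\partial$ refer to $\theta+i\eta$. By (25), as $\eta\to0$,
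$$
e^{-ilm\theta}\big(v_{lm},\;l^{-j}\partial^jv_{lm},\;l^{-j}\bar\partial^jv_{lm}\big)_{j\le k}\longrightarrow\big(U_m,\;\partial^jU_m,\;\bar\partial^jU_m\big)_{j\le k}(0,1)\,e,
$$
uniformly in $\theta$. By (26), $\dot v_{lm}$ stays bounded at these points.

The limiting jets span $\mathbb C^{2k+1}$. To see this, note that for $m>0$ the quantity $e^m\partial^jU_m(0,1)$ is a polynomial in $m$ of degree $j+1$, while $e^m\bar\partial^jU_m(0,1)$ has degree at most one. So in a linear relation valid for all $m$, the coefficient of each $\partial^j$ with $j\ge1$ vanishes. Negative $m$ eliminate the $\bar\partial^j$, and then the remaining coefficient vanishes.

Choose finitely many $m$ whose jets form a basis, and solve (19) for its coefficients. We find that $l^jb_j$ is bounded. Thus $b_j\to0$ at $\gamma$ for $j\ge1$. This conclusion is unchanged on returning to the coordinate $z$. ∎
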